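# Chords and secants: the finiteness of R-equivalence on cubic surfaces over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational points of a smooth cubic surface over a number field fall into finitely many R-equivalence classes. No assumption is made on the Galois action on the 27 lines. The proof uses the embedding of a universal torsor in the cone over the Cayley plane. We show that pairs of points of the torsor, modulo the Néron–Severi torus, correspond birationally to pairs of points of a five-dimensional torus quotient. This yields a cohomological criterion for R-equivalence, which we verify by strong approximation.

All fields have characteristic zero, except residue fields of valuations. Geometric assertions are meant over an algebraic closure $\bar k$ of the ground field $k$, and 'general' means 'in a suitable dense Zariski open set'. Products and quotients of vectors are taken coordinate by coordinate.

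## 1. Introduction

Given two points $x,y$ of a cubic hypersurface, denote by $x\circ y$ the third point in which the line $xy$ meets it. On a smooth plane cubic, this law satisfies the *'medial identity'*
$$
(z_1\circ z_3)\circ(z_2\circ z_4)=(z_1\circ z_4)\circ(z_2\circ z_3),\tag{Med}
$$
which expresses the associativity of the group law. On a cubic surface $X$, the identity fails and there is no group law.

To remedy this, Manin [Ma] introduced *R-equivalence*: two points of $X(k)$ are R-equivalent, written $x\sim y$, if they are joined by a chain of rational curves $\mathbf P^1_k\to X$. He showed that the chord law makes $X(k)/R$ into a commutative Moufang loop, and that this loop is finite over a local field. Kollár [K99] extended this local finiteness to all smooth projective rationally connected varieties.

Over a number field, the finiteness of $X(k)/R$ is the analogue of the weak Mordell–Weil theorem. The question goes back to Manin's work; see [Wi, §1.6] and [STZ, §1] for its status for rational surfaces and beyond. The classical approach to it is the following result.

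**Theorem** (Colliot-Thélène and Sansuc [CS87, Prop. 2.8.13]). *Let $X$ be a smooth projective geometrically rational surface over a field $k$ finitely generated over $\mathbf Q$. If every universal torsor over $X$ with a $k$-point is stably $k$-rational, then $X(k)/R$ is finite.*

Here is what is known about this hypothesis.

- It holds for conic bundles with four singular fibres [CSk].
- Tschinkel and Zhang [TZ] recently proved it for quartic del Pezzo surfaces. This covers the cubic surfaces containing a rational line.
- Scavia, Tschinkel and Zhang [STZ] showed that it fails for some conic bundles and some del Pezzo surfaces of degrees 2 and 1. They also found conic bundle surfaces over $\mathbf Q(s,t)$ with infinitely many R-classes.

For general cubic surfaces, to our knowledge, neither the hypothesis nor the conclusion has been established. Results over local fields can be found in [SD] and [KSH]. We prove the conclusion over number fields, without deciding the hypothesis.

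**Theorem 1.1.** *For every smooth cubic surface $X$ over a number field $k$, the set $X(k)/R$ is finite.*

$$\star$$

Let us describe the geometry behind this result. Let $k$ be any field with $X(k)\neq\emptyset$, let $T$ be the Néron–Severi torus of $X$, and let $\rho:\mathcal T\to X$ be a suitable universal torsor. The 27 lines provide coordinates on $\mathcal T$, with values in a vector space $V$ of dimension 27. Following Serganova and Skorobogatov [SS07, SS10] (see also [De]), one has $T$-stable cones
$$
\mathcal T\subset\mathcal Z_2\subset\mathcal Z_3\subset V\qquad\text{with}\qquad \mathcal T\cdot\mathcal T\subset\mathcal Z_2,\quad \mathcal Z_2\cdot\mathcal T\subset\mathcal Z_3,
$$
where $\mathcal Z_3$ is the cone over the Cayley plane. Let $\mathcal Z_2^\times$ be the part of $\mathcal Z_2$ where no coordinate vanishes, and $\pi:\mathcal Z_2^\times\to\mathcal M$ its quotient by $T$. To a pair $(p,q)$ of points of $\mathcal T$ we attach the scheme
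$$
\mathcal C(p,q)=\big\{\,\pi(E)\in\mathcal M\ \big|\ E\cdot\langle p,q\rangle\subset\mathcal Z_3\,\big\}.
$$

**Theorem 1.2.**

1. *R-equivalence is trivial, over every extension of $k$, on a smooth projective compactification of $\mathcal Z_2^\times$.*
2. *For general $(p,q)$, the scheme $\mathcal C(p,q)$ has length two. It determines the unordered pair $\{p,q\}$ up to scalars and the diagonal action of $T$. In particular, there is a rational map $\psi:\mathrm{Hilb}^2\mathcal M\dashrightarrow X$ such that $\psi(\mathcal C(p,q))=\rho p\circ\rho q$.*
3. *Let $e_1,\dots,e_4\in\mathcal T$ be general, with images $z_1,\dots,z_4$ in $X$. The two sides of* (Med) *have natural lifts $p,q$ to $\mathcal T$. The second point applies to them, and $\mathcal C(p,q)=\{\pi(e_1e_2),\pi(e_3e_4)\}$.*

The closest precedent for the second point is [TZ], whose proof rests on the secant lines of the torsor of a quartic del Pezzo surface.

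For rational $p$ and $q$, the scheme $\mathcal C(p,q)$ is a point of $\mathcal M$ over a quadratic algebra $L$. Lifting it to $\mathcal Z_2^\times$ is obstructed by a class $\beta(p,q)\in H^1(L,T)$. By the first two points, all pairs with $\beta(p,q)=0$ give R-equivalent points $\rho p\circ\rho q$. The third point provides one such pair. Over a number field we show that, for nearby pairs, $\beta$ can be killed by moving $q$ in its fibre. A compactness argument then gives Theorem 1.1.

Section 2 contains preliminaries. The three points of Theorem 1.2 are proved in Sections 3, 4 and 5. We study the ramification of $\beta$ in Section 6, prove Theorem 1.1 in Section 7, and list some questions in Section 8.

## 2. Preliminaries: R-equivalence, torsors and the Cayley plane

Let $X\subset\mathbf P^3_k$ be a smooth cubic surface with a $k$-point. It is $k$-unirational [K02]. We denote by $\mathcal L$ its set of lines, by $X^\times$ their complement, and by $k'$ their splitting field. We set
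$$
G=\mathrm{Gal}(k'/k),\qquad\Lambda=\mathrm{Pic}(X_{\bar k}),\qquad\Lambda^\vee=\mathrm{Hom}(\Lambda,\mathbf Z).
$$
The torus $T$ has character group $\Lambda$. A *triangle* is a set of three coplanar lines, and a *sixer* is a set of six disjoint lines.

### 2.1. Results used without proof

**(F1)** A rational map between smooth projective varieties induces a map on R-classes. This map is given by evaluation on the domain of definition, and it is bijective if the rational map is birational. This follows from [CS77, Prop. 10] and resolution of indeterminacy.

**(F2)** On a projective scheme over a discrete valuation ring, specialization respects R-equivalence ([K04], [CT, Thm. 6.1]). Consequently, if $Y$ is smooth and projective and its two generic points over $k(Y\times Y)$ are R-equivalent, then any two points of $Y(K)$ are R-equivalent, for every $K/k$.

**(F3)** Over $\bar k$, a universal torsor over $X$ has trivial Picard group and only constant units. The class $\mathrm{cl}(x)\in H^1(K,T)$ of its fibre at $x\in X(K)$ depends only on the R-class of $x$. It takes finitely many values if $K$ is a number field [CS87, §§2.1, 2.7].

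**(F4)** Over a number field, the complement of a closed subset of codimension at least 2 in affine space satisfies strong approximation off any given place [We, Lemma 1.1].

**(F5)** For a number field $K$, let $\mathrm{Sha}(K,T)$ be the group of everywhere locally trivial classes in $H^1(K,T)$. If $T$ is split by an extension of $K$ with group $G$ and decomposition groups $G_v$, then $\mathrm{Sha}(K,T)$ is dual to the kernel of $H^2(G,\Lambda)\to\prod_vH^2(G_v,\Lambda)$. Under this duality, corestriction corresponds to restriction (Tate–Nakayama duality; see [Mi, I.4]).

### 2.2. The torsor and its chord law

The tangent section of $X$ at a general $k$-point is a $k$-rational plane cubic. Hence some $k$-line $l_0$ meets $X$ in three R-equivalent points of $X^\times(k)$. Let $o$ be one of them, and let $\rho:\mathcal T\to X$ be the universal torsor which is trivial at $o$. The three points lift to $p_0,q_0,r_0\in\mathcal T(k)$, with $p_0$ over $o$.

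For $\ell\in\mathcal L$, let $w_\ell$ be the function on $\mathcal T$ with divisor $\rho^{-1}(\ell)$ and value 1 at $p_0$. These functions map $\mathcal T$ equivariantly to the étale $k$-algebra $V$ of functions on $\mathcal L$. They identify $\mathcal T^\times=\rho^{-1}(X^\times)$ with a subvariety of the torus of units $V^\times$. We have an exact sequence of $k$-tori
$$
1\to T\to V^\times\xrightarrow{\ \pi\ }\mathbb S\to1,
$$
and we write $\partial:\mathbb S(K)\to H^1(K,T)$ for its boundary map. The torus $T$ contains the scalars.

Let $\langle\ ,\ \rangle$ be the Plücker pairing on lines of $\mathbf P^3$. We normalize the Plücker vector of a general line $l$ by requiring a fixed symplectic form on $k^4$ to take the value 1 on it. Set
$$
\mathrm{pl}(l)=p_0q_0r_0\cdot\big(\langle\ell,l\rangle/\langle\ell,l_0\rangle\big)_{\ell\in\mathcal L}\in V^\times .
$$

**Lemma 2.1.** *Let $p,q\in\mathcal T^\times$ be general, and let $l$ be the line joining $\rho p$ and $\rho q$. Then $p*q=\mathrm{pl}(l)/(pq)$ is a point of $\mathcal T^\times$ over $\rho p\circ\rho q$. Moreover, $\mathcal T$ is $k$-unirational.*

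*Proof.* A character $(n_\ell)$ of $\mathbb S$ defines a function $f$ on $X$ with divisor $\sum n_\ell\ell$. On the Grassmannian, the functions $\prod_{x\in l\cap X}f(x)$ and $\prod\langle\ell,l\rangle^{n_\ell}$ have the same divisor, so they are proportional. Evaluating at $l_0$ gives the first assertion. It also gives
$$
\mathrm{cl}(x)+\mathrm{cl}(y)+\mathrm{cl}(x\circ y)=0\tag{1}
$$
whenever the three points lie in $X^\times(K)$.

Let $\varphi:\mathbf P^2\dashrightarrow X$ be dominant. The class of its generic value is constant by (F3). By (1), the dominant map $(s,s')\mapsto\varphi(s)\circ(\varphi(s')\circ o)$ lifts to $\mathcal T$. Since $T$ is unirational, so is $\mathcal T$. ∎

The law $*$ is defined over $k$, it is commutative, and $p*(p*q)=q$.

### 2.3. The cones $\mathcal Z_n$

Fix $\ell\in\mathcal L$. Choose a parameter $t$ over $k'$ on the pencil of planes through $\ell$, with $t(o)=\infty$. The five tritangent planes correspond to distinct finite values $t_1,\dots,t_5$. Let $\ell_i',\ell_i''$ be the two other lines in the $i$-th plane, and set
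$$
\mu_\ell(w)=\big(w_{\ell_i'}w_{\ell_i''}\big)_{i=1}^5,\qquad U_\ell^n=\big\{(f(t_i))_{i=1}^5\ \big|\ \deg f\le n\big\}.
$$
The $\mu_\ell$ are the maps $\mathrm{Ver}_\mu$ of [SS10]; on the torus quotient of the Cayley plane they induce the face maps of [Pi, §7].

For $p\in\mathcal T$ one has $\mu_\ell(p)\in U^1_\ell$. This vector is proportional to $(t_i-t(\rho p))_i$ when $t(\rho p)$ is finite. We define
$$
\mathcal Z_n=\big\{w\in V\ \big|\ \mu_\ell(w)\in U_\ell^n\text{ for all }\ell\big\},\qquad\mathcal Z_n^\times=\mathcal Z_n\cap V^\times,\qquad\mathcal M=\pi(\mathcal Z_2^\times).
$$
These are defined over $k$. We will often use the following immediate facts:

- $\mathcal Z_m\mathcal Z_n\subset\mathcal Z_{m+n}$;
- $w\in\mathcal Z_2$ if and only if $w\mathcal T\subset\mathcal Z_3$;
- a nonzero vector of $U_\ell^n$ has at least $5-n$ nonzero entries.

### 2.4. The cones in coordinates

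A sixer $a_1,\dots,a_6$ presents $X_{\bar k}$ as the blow-up of six points, represented by vectors $P_i\in\bar k^3$. Let $l_{ij}(x)=\det(P_i,P_j,x)$, and let $Q_i$ be an equation of the conic through the $P_j$ with $j\ne i$. The corresponding lines of $X$ are denoted by $c_{ij}$ and $b_i$. We use the same letters for the coordinates $w_\ell$.

The pairs occurring in $\mu_\ell$ are:

- for $\ell=b_i$, the pairs $(a_j,c_{ij})$ with $j\neq i$;
- for $\ell=a_i$, the pairs $(b_j,c_{ij})$ with $j\ne i$;
- for $\ell=c_{56}$, the pairs $(c_{12},c_{34})$, $(c_{13},c_{24})$, $(c_{14},c_{23})$, $(a_5,b_6)$, $(a_6,b_5)$, and similarly for the other $c_{ij}$.

After multiplying the coordinates by constants, $\mathcal T^\times$ is parametrized by
$$
c_{ij}=l_{ij}(x)/(a_ia_j),\qquad b_i=Q_i(x)\Big/\prod_{j\ne i}a_j .
$$
On $\mathcal Z_n$ we rescale by the $n$-th powers of these constants, and we set $c_{ji}=(-1)^nc_{ij}$. Products are then respected.

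Put $D_{ij}=\prod_{m\ne i,j}l_{ij}(P_m)=D_{ji}$. Lagrange interpolation gives, for five pairwise independent vectors $u_i$ of a two-dimensional space,
$$
\sum_{i=1}^5\frac{u_i^3}{\prod_{j\ne i}\det(u_i,u_j)}=0.\qquad\text{In particular,}\qquad\sum_{j\ne i}\frac{l_{ij}^3}{D_{ij}}=0.\tag{2}
$$

The next two lemmas are explicit forms of results of [SS10]. We include proofs because we need the formulas.

**Lemma 2.2.** *There are nonzero constants $\lambda_i$ with the following property. Set $\mathbf a=(a_i)$ and $\mathbf b=(\lambda_ib_i)$ in $\bar k^6$, and let $\omega$ be the 2-form with coefficients $c_{ij}/D_{ij}$. Then the equations of $\mathcal Z_3$ attached to the lines $b_i$, $c_{ij}$ and $a_i$ are, respectively,*
$$
\iota_{\mathbf a}\omega=0,\qquad\tfrac12\,\omega^2=\iota_{\mathbf a}\iota_{\mathbf b}\mathrm{vol},\qquad\iota_{\mathbf b}\omega=0.\tag{3}
$$

*Proof.* Each component of (3) is a nonzero linear relation among the entries of one $\mu_\ell$. The hyperplane $U^3_\ell$ is spanned by the vectors $\mu_\ell(p^3)$ with $p\in\mathcal T^\times$. So it suffices to verify (3) at $p^3$, and we may take all $a_i=1$.

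The first equation is (2). It implies that $\frac12\omega^2=\iota_{\mathbf a}\iota_{\mathbf d}\mathrm{vol}$ for some vector $\mathbf d$. Up to sign, $d_5-d_6$ is equal to
$$
\omega_{12}\omega_{34}-\omega_{13}\omega_{24}+\omega_{14}\omega_{23}=\frac1\delta\sum_{i=1}^3\frac{C_i(x)^3}{C_i(P_5)C_i(P_6)} .
$$
Here $C_1=l_{12}l_{34}$, $C_2=-l_{13}l_{24}$ and $C_3=l_{14}l_{23}$ have sum zero, and $\delta$ is the product of the four determinants formed from $P_1,\dots,P_4$.

Apply (2) to the members $C_1,C_2,C_3,Q_5,Q_6$ of the pencil of conics through $P_1,\dots,P_4$. We get $d_5-d_6=\lambda_{56}Q_5^3-\lambda_{65}Q_6^3$ with nonzero constants, and likewise for every pair of indices. The $Q_i^3$ are linearly independent, so summing over $ij,jm,mi$ shows that $\lambda_{ij}=\lambda_i$ does not depend on $j$. This proves the second equation.

It follows that $\omega\wedge\iota_{\mathbf b}\omega=0$. Since $\omega^2\neq0$ at a general point, the third equation holds as well. ∎

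These are the standard equations of the cone over the Cayley plane $E_6/P_1$. They are the partial derivatives of Cartan's cubic
$$
N(w)=\sum_\tau\gamma_\tau w_\tau,\qquad w_\tau=\prod_{\ell\in\tau}w_\ell,
$$
where $\tau$ runs over the 45 triangles and all the $\gamma_\tau$ are nonzero.

We view an element $\sigma\in\mathrm{Sym}^2\bar k^3$ as a quadratic form on the space of linear forms.

**Lemma 2.3.** *For each $w\in\mathcal Z_2$ there is a unique $\sigma=\sigma(w)$ with $\sigma(l_{ij})=a_ia_jc_{ij}$ for all $i\ne j$. The map $w\mapsto(\mathbf a,\sigma)$ identifies the open set $\prod a_i\ne0$ of $\mathcal Z_2$ with $\mathbf G_m^6\times\mathrm{Sym}^2\bar k^3$. On this set,*
$$
b_i=\{Q_i,\sigma\}\Big/\prod_{j\ne i}a_j,\qquad\text{where}\quad\{Q,\sigma\}=2\,\mathrm{tr}(Q\sigma Q\sigma)-\mathrm{tr}(Q\sigma)^2 .
$$

*Proof.* The equations attached to $b_i$ say that the numbers $a_ia_jc_{ij}$ are the values at the points $l_{ij}$ of a quadratic form on the line $P_i^\perp$ of the dual plane. These six forms glue to a section of $\mathcal O(2)$ on a nodal sextic. Such a section extends uniquely to the plane, which gives $\sigma$.

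Conversely, let $(\mathbf a,\sigma)$ be given. The expression $\{Q,\sigma\}$ is quadratic in $Q$, and $\{ll',\sigma\}=\sigma(l)\sigma(l')$. So the stated values of the $b_i$ are the unique solution of the equations attached to the $c_{ij}$.

For the resulting point $w$ and any $p\in\mathcal T$, the product $wp$ satisfies the first two equations of (3). It satisfies the third where $\omega^2\ne0$, hence everywhere. Thus $w\in\mathcal Z_2$. ∎

In particular, $\mathcal Z_2^\times$ is smooth and geometrically integral of dimension 12. Each sixer identifies $\mathcal M_{\bar k}$ with an open subset of $\mathbf P(\mathrm{Sym}^2\bar k^3)=\mathbf P^5$. Note also that $\{Q,xy\}=Q(x)Q(y)$ for $x,y\in\bar k^3$.

## 3. Conics on $\mathcal Z_2$

Let $\mathcal Z^c$ be a smooth projective compactification of $\mathcal Z_2^\times$. The argument below is modelled on the study of entry loci of secant defective varieties [Za].

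**Proposition 3.1.** *For every extension $K/k$, all points of $\mathcal Z^c(K)$ are R-equivalent.*

*Proof.* For $p\in\mathcal T$ one has $p_\tau=h_\tau(x)$, where $x\in\bar k^4$ represents $\rho p$ and $h_\tau$ is an equation of the plane of $\tau$. Hence the cubic form
$$
N_x(w)=N(pw)=\sum_\tau\gamma_\tau h_\tau(x)w_\tau
$$
depends linearly on $x$. Writing $N_x(\cdot,\cdot,\cdot)$ for its polarization, we see that $\mathcal Z_2$ is defined by the equations $N_x(w,w,\cdot)=0$ for $x\in\bar k^4$.

Let $E_0,E_1\in\mathcal Z_2^\times$ be general. Let $\mathbb T_0,\mathbb T_1\subset V$ be their tangent spaces, and set $\phi(x)=N_x(E_0,E_1,\cdot)$.

*The map $\phi$ is injective.* It suffices to check this when $E_1$ has coordinates $a_1=a_2=1$ and all others zero. This point lies in the closure of $\mathcal Z_2^\times$ by Lemma 2.3. If $\phi(x)=0$, the coefficients of $c_{1j}$ and $c_{2j}$ for $j\ge3$ show that $x$ lies on four planes through $a_1$ and on four planes through $a_2$. So $x=0$.

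The forms $\phi(x)$ vanish on $\mathbb T_0+\mathbb T_1$. Therefore $\dim(\mathbb T_0\cap\mathbb T_1)\ge24-23=1$.

*The intersection is spanned by a vector $u\in V^\times$.* Consider the cocharacter $\ell\mapsto-\ell\cdot(a_1+a_2)$ of $T$. Its weights are nonnegative exactly on the twelve coordinates $a_1,\dots,a_6$ and $c_{ij}$ with $i,j\ge3$. Let $V_+$ be the corresponding coordinate subspace.

The six $l_{ij}^2$ with $i,j\ge3$ form a basis of the quadratic forms. By Lemma 2.3, $\mathbb T_1$ therefore projects isomorphically onto $V_+$. So $\mathbb T_1$ tends to $V_+$ when $E_1$ is sent to infinity by this cocharacter.

We compute $\mathbb T_0\cap V_+$ by applying Lemma 2.3 to the sixer $b_1,\dots,b_6$. This exchanges the roles of the $a_i$ and the $b_i$. A vector of the intersection has all $db_i=0$, and its $d\sigma$ vanishes on the $l_{1j}$ and the $l_{2j}$. So the intersection is the line spanned by $d\sigma=P_1P_2$.

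The $a_2$-coordinate of this vector is, up to a nonzero factor, the derivative of $\{Q_2,\sigma\}$ in the direction $P_1P_2$. This derivative is not identically zero, since
$$
\{Q_2,(x+sP_1)P_2\}=Q_2(x+sP_1)\,Q_2(P_2).
$$
Hence, for a general pair, $\mathbb T_0\cap\mathbb T_1$ is a line whose $a_2$-coordinate is nonzero. Any line of $X$ can play the role of $a_2$, which proves the claim.

*One has $N_x(u,u,\cdot)=\nu\,\phi(x)$ for a constant $\nu$.* Let $x$ come from $p\in\mathcal T^\times$. Since $\phi(x)\neq0$, the points $pE_0$ and $pE_1$ are not joined by a line of the Cayley plane. By the Bruhat decomposition, an element of $E_6$ moves them to the coordinate points of two meeting lines $\ell',\ell''$. Let $\ell$ complete the triangle.

The intersection of the tangent spaces at these two points is supported on the eight other lines meeting $\ell$. On this subspace, only the partial derivative of $N$ with respect to $w_\ell$ can be nonzero. So $N_x(u,u,\cdot)$ is a multiple of $\phi(x)$.

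Both expressions are linear in $x$ and $\phi$ is injective. We thus obtain an endomorphism of $\bar k^4$ having every point of $X^\times$ as an eigenvector. It must be a scalar $\nu$.

*Conclusion.* The point $s_0E_0+su+s_1E_1$ lies in $\mathcal Z_2$ exactly when $2s_0s_1+\nu s^2=0$. Take for $(E_0,E_1)$ the generic pair. We may choose $u$ over its field of definition, and then $\nu$ belongs to this field too.

If $\nu=0$, two lines of $\mathcal Z_2$ join $E_0$ to $u$ and $u$ to $E_1$, and $u\in\mathcal Z_2^\times$. If $\nu\ne0$, the curve
$$
s\longmapsto\big(E_0+su-\tfrac\nu2s^2E_1\big)\big/\big(1-\tfrac\nu2s^2\big)
$$
joins $E_0$ to $E_1$. We conclude by (F2). ∎

## 4. Secant lines of the torsor and pairs of points of $\mathcal M$

### 4.1. Regular pairs

For $p,q\in\mathcal T^\times$, set $\mu_\ell(p,q)=\mu_\ell(p+q)-\mu_\ell(p)-\mu_\ell(q)$. A point $E\in\mathcal Z_2$ satisfies $E\cdot\langle p,q\rangle\subset\mathcal Z_3$ if and only if $\mu_\ell(E)\mu_\ell(p,q)\in U^3_\ell$ for all $\ell$. Explicitly, this reads
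$$
\sum_{i=1}^5\frac{E_{\ell_i'}E_{\ell_i''}\,\big(p_{\ell_i'}q_{\ell_i''}+p_{\ell_i''}q_{\ell_i'}\big)}{\prod_{j\ne i}(t_i-t_j)}=0\qquad(\ell\in\mathcal L).\tag{4}
$$
These equations define the subscheme $\mathcal C(p,q)\subset\mathcal M$. It depends only on the orbit of $(p,q)$ under the group $\Gamma$ generated by the diagonal action of $T$, the scalars on each factor, and the exchange of the factors.

Fix a sixer. Let $W_i$ be the three-dimensional space of ternary quadratic forms singular at $P_i$, and put
$$
m_i=\sum_{j\ne i}\big(a_j(p)c_{ij}(q)+a_j(q)c_{ij}(p)\big)\frac{l_{ij}^2}{D_{ij}}\ \in W_i .
$$
By polarizing (2), we see that $m_i$ is the image of $\mu_{b_i}(p,q)$ under a surjection $\bar k^5\to W_i$ with kernel $U^1_{b_i}$. The same identity and the skew-symmetry of the $c_{ij}$ give
$$
\sum_ia_i(p)\,m_i=\sum_ia_i(q)\,m_i=0.\tag{5}
$$

If $\mathbf a(p)$ and $\mathbf a(q)$ are proportional, then $\mu_{b_i}(p,q)\in U^1_{b_i}$ and all the $m_i$ vanish. So in every case the $m_i$ span a space of dimension at most 4.

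Finally, equation (4) for the line $b_i$, multiplied by $a_i(E)$, says that $\sigma(E)$ is orthogonal to $m_i$.

Call a four-dimensional space $W$ of ternary quadratic forms *good* if each $W\cap W_i$ is one-dimensional and any four of these six intersections span $W$. Call $(p,q)$ *regular* if:

- **(i)** no conic contained in $X$ passes through both $\rho p$ and $\rho q$;
- **(ii)** for every sixer, the $m_i$ are nonzero and span a good space.

Regular pairs form a $\Gamma$-stable open subset $\mathcal B\subset\mathcal T^\times\times\mathcal T^\times$, defined over $k$.

**Lemma 4.1.** *The set $\mathcal B$ is not empty.*

*Proof.* It suffices to check each open condition separately. Act on $q$ by the cocharacter with weights $\epsilon_j$ on $a_j$ and $-\epsilon_i-\epsilon_j$ on $c_{ij}$, where $\epsilon=(2,1,1,-1,-1,-2)$. At infinity, $m_2,m_3,m_4,m_5$ tend projectively to
$$
l_{12}^2,\quad l_{13}^2,\quad l_{46}^2,\quad l_{56}^2 .
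$$
The first form lies in $W_2$. The three others have independent differentials at $P_2$.

So for a general pair, $m_2\neq0$, the span $W$ has dimension 4, and $W\cap W_2$ is one-dimensional. The same holds for every index, by renumbering.

The relations among the $m_i$ are then spanned by (5). Hence any four $m_i$ are independent if and only if the six ratios $a_i(q)/a_i(p)$ are distinct, which holds in general. ∎

### 4.2. The correspondence

**Proposition 4.2.** *The schemes $\mathcal C(p,q)$ form a finite flat family of degree two over $\mathcal B$. For each sixer, $\mathcal C(p,q)$ spans the line $\mathbf P(W^\perp)\subset\mathbf P^5$.*

*Proof.* Fix a sixer. For $\sigma\in W^\perp$, let $E_\sigma\in\mathcal Z_2$ be the point given by Lemma 2.3 with all $a_i=1$. Write $(\mathbf a_0,\mathbf b_0,\omega_0)$ for $E_\sigma p$ and $(\mathbf a_1,\mathbf b_1,\omega_1)$ for $E_\sigma q$. The equations (4) amount to the vanishing of
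$$
\begin{aligned}
A&=\iota_{\mathbf a_0}\omega_1+\iota_{\mathbf a_1}\omega_0,\\
\Theta&=\omega_0\wedge\omega_1-\iota_{\mathbf a_0}\iota_{\mathbf b_1}\mathrm{vol}-\iota_{\mathbf a_1}\iota_{\mathbf b_0}\mathrm{vol},\\
B&=\iota_{\mathbf b_0}\omega_1+\iota_{\mathbf b_1}\omega_0 .
\end{aligned}
$$
From (3) one gets
$$
\iota_{\mathbf a_j}\Theta=\omega_j\wedge A,\qquad\iota_{\mathbf b_j}\Theta=\omega_j\wedge B\qquad(j=0,1).\tag{6}
$$

The condition $\sigma\in W^\perp$ means that $A=0$. The vectors $\mathbf a_0,\mathbf a_1$ are independent and do not depend on $\sigma$. So (6) gives
$$
\Theta=\chi(\sigma)\,\iota_{\mathbf a_0}\iota_{\mathbf a_1}\mathrm{vol}
$$
for a quadratic form $\chi$ on the two-dimensional space $W^\perp$.

*The equation $\chi=0$ implies $B=0$.* This is clear if all the $b_i(E_\sigma)$ vanish, so suppose they do not. If $\omega_0^2=\omega_1^2=0$, then $\mathbf b_j$ is a nonzero multiple of $\mathbf a_j$ for $j=0,1$. The vectors $(Q_i(\rho p))_i$ and $(Q_i(\rho q))_i$ are then proportional. So the two points lie on a member of the pencil $\langle Q_5,Q_6\rangle$, contrary to (i).

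Hence the wedge product with $\omega_0$ or with $\omega_1$ is injective on 1-forms. By (6), $B$ then lies locally in the ideal generated by $\chi$. This remains true when $(p,q)$ varies.

*If $\sigma\ne0$ and $\chi(\sigma)=0$, then no coordinate of $E=E_\sigma$ vanishes.* Let $\Sigma\subset\mathcal L$ be the support of $E$. To any sixer, attach the graph on six vertices whose edges are the $ij$ with $a_i,c_{ij},a_j\in\Sigma$.

The point $E$ satisfies all the equations (4). So, for this sixer too, $\sigma(E)\in W^\perp$. Since $W+W_i$ is the whole space of quadratic forms, a nonzero element of $W^\perp$ cannot vanish on all the $l_{ij}$ with $i$ fixed. Therefore the graph is either empty or has all its degrees at least 3.

Call *chain* a triple of lines in which the middle one meets the two others, these being disjoint. Every chain is $(a_1,c_{12},a_2)$ for some sixer, and $a_3,\dots,a_6$ are then exactly the lines disjoint from it. We conclude that *if $\Sigma$ contains a chain, it contains every line disjoint from that chain*.

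For the initial sixer, the graph is not empty. If $c_{12}\notin\Sigma$, the vertices 1 and 2 have a common neighbour $j$. The chain $(c_{1j},a_j,c_{2j})$ is disjoint from $c_{12}$, a contradiction. So $\Sigma$ contains every $c_{ij}$. The chain $(c_{12},c_{34},c_{15})$ is disjoint from $b_6$, so $b_6\in\Sigma$, and likewise for every $b_i$.

The zero scheme of $\chi$ in $\mathbf P(W^\perp)$ is thus contained in $\mathcal M$ and equal to $\mathcal C(p,q)$. The form $\chi$ is not zero, because $\mathcal M$ is affine. ∎

**Proposition 4.3.** *The morphism $\mathcal C:\mathcal B/\Gamma\to\mathrm{Hilb}^2\mathcal M$ is an open immersion. On its image there is therefore a $k$-morphism $\psi$ to $X$ with $\psi(\mathcal C(p,q))=\rho p\circ\rho q$.*

*Proof.* Both varieties are integral of dimension 10, and the target is smooth. By Zariski's main theorem, it suffices to prove injectivity. Suppose that $\mathcal C(p',q')=\mathcal C(p,q)$.

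For each sixer, the two pairs have the same space $W$. So $m_i'$ is a nonzero multiple of $m_i$, both spanning $W\cap W_i$. Compare the relations (5) for the two pairs. We obtain a projectivity $\mathbf P\langle p',q'\rangle\to\mathbf P\langle p,q\rangle$ which sends the zero of $w_\ell$ to the zero of $w_\ell$, for each $\ell$ in the sixer.

These six zeros are distinct, so two sixers with three common lines give the same projectivity. Any two sixers are connected by such steps, since the Weyl group is generated by $\mathfrak S_6$ and one quadratic transformation. One projectivity thus works for all 27 lines. This means that $g\cdot\langle p',q'\rangle=\langle p,q\rangle$ for some $g\in V^\times$.

Fix $\ell$. By (i), the span of $\mu_\ell(\langle p,q\rangle)$ is the three-dimensional space $U=U^1_\ell\oplus\bar k\,\mu_\ell(p,q)$. This space is the same for both pairs, so it is stable under multiplication by $\mu_\ell(g)$.

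Suppose that $\mu_\ell(g)$ is not constant. Then $U$ is the direct sum of its projections to the blocks of a nontrivial partition of the five coordinates. A block of size $r$ contributes at least $\min(r,2)$ to the dimension. So the sizes are 4 and 1, and $U$ contains a coordinate vector. But $\mu_\ell(E)\,U\subset U^3_\ell$ for $\pi(E)\in\mathcal C(p,q)$, and $U^3_\ell$ contains no coordinate vector.

Hence every $\mu_\ell(g)$ is constant, which forces $g\in T$. Indeed, modulo $T$ we may assume that $g$ has coordinates $a_1=\dots=a_6=c_{12}=1$. Constancy then gives $c_{ij}=1$ and $b_i=1$ for all indices.

Finally, $sp+s'q$ lies in $\mathcal Z_1$ only when $ss'=0$. So $\{gp',gq'\}=\{p,q\}$ up to scalars. ∎

### 4.3. A criterion for R-equivalence

Let $\mathcal B_0\subset\mathcal B$ be the dense open set where $\mathcal C$ is reduced. For $(p,q)\in\mathcal B_0(K)$, write $\mathcal C(p,q)=\mathrm{Spec}\,L$, with $L$ a quadratic étale $K$-algebra. Let $E\in\mathcal M(L)$ be the tautological point, and set
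$$
\beta(p,q)=\partial E\in H^1(L,T).
$$

**Corollary 4.4.** *The points $\rho p\circ\rho q$, for $(p,q)\in\mathcal B_0(K)$ with $\beta(p,q)=0$, are all R-equivalent in $X(K)$.*

*Proof.* If $\beta(p,q)=0$, then $E$ lifts to $\widetilde E\in\mathcal Z_2^\times(L)$. This gives a $K$-point of the smooth projective variety $\mathrm{Hilb}^2\mathcal Z^c$. The rational map $\mathrm{Hilb}^2\mathcal Z^c\dashrightarrow X$ induced by $\psi$ is defined at this point, with value $\rho p\circ\rho q$.

By Proposition 3.1, a chain of rational curves over $L$ joins $\widetilde E$ to the unit $\mathbf 1\in\mathcal Z_2^\times(k)$. Together with its conjugate, it gives a chain over $K$ in $\mathrm{Sym}^2\mathcal Z^c$ ending at $2\cdot\mathbf 1$. Over any field-valued point, the fibre of $\mathrm{Hilb}^2\to\mathrm{Sym}^2$ is a point or a projective space. So the chain lifts, and all the points of $\mathrm{Hilb}^2\mathcal Z^c$ obtained in this way are R-equivalent. Apply (F1). ∎

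## 5. The two sides of the medial identity

We now exhibit pairs for which $\mathcal C$ can be computed.

**Proposition 5.1.** *For general $e_1,\dots,e_4\in\mathcal T$, set*
$$
p=(e_1*e_3)*(e_2*e_4),\qquad q=(e_1*e_4)*(e_2*e_3).
$$
*Then $(p,q)\in\mathcal B_0$ and $\mathcal C(p,q)=\{\pi(e_1e_2),\pi(e_3e_4)\}$.*

*Proof.* Put $z_i=\rho e_i$ and $z_{ij}=z_i\circ z_j$. Consider the hexagon with successive vertices
$$
z_{13},\ z_1,\ z_{14},\ z_{23},\ z_2,\ z_{24},
$$
and successive sides $l_1=z_{13}z_1,\ \dots,\ l_6=z_{24}z_{13}$. The sides meet $X$ again at $z_3,z_4,\rho q,z_3,z_4,\rho p$ respectively. By the definition of $*$,
$$
g:=\frac qp=\frac{\mathrm{pl}(l_1)\,\mathrm{pl}(l_3)\,\mathrm{pl}(l_5)}{\mathrm{pl}(l_2)\,\mathrm{pl}(l_4)\,\mathrm{pl}(l_6)} .
$$

*A polynomial attached to the hexagon.* Fix $\ell\in\mathcal L$. Take affine coordinates $(t,y)$, with $y\in\mathbf A^2$, on the complement of the plane $t=\infty$. The equation $F(t,y)$ of $X$ has degree at most 2 in $y$. Each side $l_j$ is the graph of an affine function $y_j(t)$. The roots of the cubic $F_j(t)=F(t,y_j(t))$ are the values of $t$ on $l_j\cap X$.

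For each value of $t$, choose an affine map $y\mapsto M(y)$ to traceless $2\times2$ matrices such that $M(y)^2=F(t,y)\,\mathrm{Id}$. Set
$$
M_j=M(y_j(t)),\qquad\Phi(t)=\mathrm{tr}(M_1M_2\cdots M_6).
$$
The anticommutator $M_iM_j+M_jM_i$ is the scalar $B_{ij}(t)$ obtained by polarizing $F(t,\cdot)$. It is a polynomial in $t$ of degree at most 3. The usual trace formula in a Clifford algebra gives $\Phi=\frac14\mathrm{Pf}\big((B_{ij})_{i<j}\big)$. So $\Phi$ does not depend on the choice of $M$, and it is a polynomial of degree at most 9.

At the value of $t$ at a vertex, two cyclically consecutive matrices are equal and have square zero. So $\Phi$ vanishes at these six values. They are distinct, since any two vertices form a general pair of points of $X$. Let $\Psi$ be the quotient of $\Phi$ by the six linear factors; it has degree at most 3.

*The two points of $\mathcal C(p,q)$.* At $t=t_i$ we have $F=f'f''$, where $f',f''$ are affine equations of $\ell_i',\ell_i''$. We may take $M=\begin{pmatrix}0&f'\\ f''&0\end{pmatrix}$. Up to a factor independent of $j$, one has $f'(y_j(t_i))=\langle\ell_i',l_j\rangle/\langle\ell,l_j\rangle$, and similarly for $f''$. Computing the trace, we get
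$$
\frac{\Phi(t_i)}{(F_2F_4F_6)(t_i)}=\frac{g_{\ell_i'}+g_{\ell_i''}}{g_\ell}.
$$
The roots of $F_2F_4F_6$ are the values of $t$ at the six vertices and at $z_3,z_4,\rho p$. Multiplying by $\mu_\ell(p)$ therefore gives, up to a nonzero scalar,
$$
\mu_\ell(p,q)=\left(\frac{\Psi(t_i)}{(t_i-t(z_3))(t_i-t(z_4))}\right)_{i=1}^5.\tag{7}
$$
Hence $\mu_\ell(e_3e_4)\,\mu_\ell(p,q)\in U^3_\ell$ for every $\ell$, so $\pi(e_3e_4)\in\mathcal C(p,q)$. Exchanging $(e_1,e_2)$ with $(e_3,e_4)$ fixes $p$ and $q$. So $\pi(e_1e_2)\in\mathcal C(p,q)$ as well.

*One has $\mu_\ell(p,q)\notin U^1_\ell$.* Otherwise (7) would force $\Psi$, hence $\Phi$, to vanish at $t(z_3)$. At this value the conic $F=0$ is smooth, and $M_1=M_4$ has rank one. So
$$
\Phi(t(z_3))=\mathrm{tr}(M_1M_2M_3)\,\mathrm{tr}(M_4M_5M_6).
$$
The trace of a product of three traceless matrices vanishes only if they are linearly dependent. If the first factor vanished, $z_3$ would lie in the plane spanned by $l_2$ and $l_3$. This plane contains $z_1,z_4,z_{23}$, so it would contain all four $z_i$, which is false. The second factor is treated in the same way, using $l_5$ and $l_6$.

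*Condition* (ii). For any sixer, the $m_i$ are now nonzero. They lie in the orthogonal $W$ of the pencil spanned by $\sigma(e_1e_2)$ and $\sigma(e_3e_4)$. In the plane model, these two tensors are proportional to $z_1z_2$ and $z_3z_4$.

A general pencil of conics is spanned by two singular members, so $W$ is a general four-dimensional space. Goodness is an open condition, nonempty by Lemma 4.1. So $W$ is good, and the $m_i$ span it.

*Condition* (i). Let $z_4$ tend to $z_1$ along a variable tangent direction. The limit of $\rho p$ does not depend on this direction. The limit of $\rho q$ is $z\circ z_{23}$, where $z$ runs over the tangent section at $z_1$.

These limits form a curve which projects from $z_{23}$ onto an irreducible plane cubic. So this curve is not contained in a conic. Hence none of the 27 conic fibrations of $X$ takes identically the same value at $\rho p$ and $\rho q$.

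The pair is thus regular, and Proposition 4.2 completes the proof. ∎

## 6. The ramification of the class $\beta$

### 6.1. Supports

A *root* is a class $\alpha\in\Lambda$ with $\alpha^2=-2$ and $\alpha\cdot K_X=0$. For a suitable sixer, $\alpha=b_i-a_i$. The lines in $\alpha^\perp$ are then the fifteen $c_{ij}$, and the twelve others satisfy $\alpha\cdot\ell=\pm1$.

**Lemma 6.1.** *Let $\Sigma\subset\mathcal L$ satisfy the following conditions:*

- **(a)** *for each $\ell\in\mathcal L$, the number of pairs $\{\ell_i',\ell_i''\}$ contained in $\Sigma$ is zero or at least three;*
- **(b)** *$-K_X$ is a nonnegative combination of the lines of $\Sigma$.*

*Let $\Sigma_0$ be the union of the triangles contained in $\Sigma$. Then either $\Sigma_0$ generates $\Lambda$, or $\Sigma_0=\mathcal L\cap\alpha^\perp$ for a root $\alpha$. In the second case $\Sigma_0$ generates $\alpha^\perp$.*

*Proof.* We first show that $\Sigma$ contains a triangle. Suppose that it does not. By (b), every line and every conic has positive intersection with some member of $\Sigma$. So $\Sigma$ contains two meeting lines, and then a chain.

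Consider the graph attached, as in Proposition 4.2, to the sixer of this chain. Let $I$ be its set of non-isolated vertices. By (a), these have degree at least 3. As there is no triangle, $b_j\notin\Sigma$ for $j\in I$. There are three cases.

- If $|I|=6$, the graph has a perfect matching. This gives a triangle of lines $c_{ij}$.
- Suppose $I=\{2,\dots,6\}$. Some line of $\Sigma$ meets $a_1$, and it must be a $c_{1j}$. The graph on $I\smallsetminus\{j\}$ has degrees at least 2, hence a perfect matching. This gives a triangle.
- Suppose $I=\{3,4,5,6\}$. The graph on $I$ is complete, so $c_{12}\notin\Sigma$. Some line of $\Sigma$ meets $a_1$; it is $b_2$ or a $c_{1j}$ with $j\in I$. If it is $b_2$, condition (a) for $\ell=c_{23}$ again provides such a $c_{1j}$. Condition (a) for $\ell=b_1$ then provides three of them. Similarly $\Sigma$ contains some $c_{2m}$ with $m\in I$. Choosing $j\ne m$ gives a triangle.

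So $\Sigma_0$ is not empty. By (a), each of its lines lies in at least three triangles contained in $\Sigma$. Starting from one triangle, we get $|\Sigma_0|\ge3+3\cdot4=15$.

Choose disjoint lines $\ell,s\in\Sigma_0$. Number the pairs attached to $\ell$ so that the first three lie in $\Sigma_0$ and so that each $\ell_i'$ is disjoint from $s$. With $c=-K_X-\ell$, the classes $s,c,\ell_1',\dots,\ell_5'$ form a basis of $\Lambda$, and
$$
-K_X=2s+3c-\sum_i\ell_i'.
$$
The group generated by $\Sigma_0$ therefore contains $s,c,\ell_1',\ell_2',\ell_3'$ and $\ell_4'+\ell_5'$. These classes generate $\alpha^\perp$ for the root $\alpha=\ell_4'-\ell_5'$.

If $\Sigma_0\not\subset\alpha^\perp$, then $\Sigma_0$ generates $\Lambda$. Otherwise $\Sigma_0=\mathcal L\cap\alpha^\perp$, by counting. ∎

### 6.2. Valuations

Let $F\supset k$ be complete for a discrete valuation $v$. Put $F'=Fk'$ and $H=\mathrm{Gal}(F'/F)$. We call $v$ *admissible* if $F'/F$ is unramified and if, for each $\ell$, the $t_i$ are integral with distinct reductions. Valuations trivial on $k$ are admissible.

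A point $E\in\mathcal M(F)$ lifts to $\widetilde E\in\mathcal Z_2^\times(F')$. The vector $v(\widetilde E)\in\mathbf Z^{\mathcal L}$ is well defined modulo $\Lambda^\vee$. We say that $E$ is *unramified* if this coset has an $H$-invariant representative. Equivalently,
$$
E\in\pi(V^\times(F))\cdot\mathbb S(\mathcal O_F).
$$
If the residue field is finite, this implies $\partial E=0$, by Lang's theorem.

**Lemma 6.2.** *Let $v$ be admissible and let $E\in\mathcal M(F)$ be ramified. Then there is a root $\alpha$ such that:*

1. *the triangles $\tau$ which minimize $v(\widetilde E_\tau)$ are exactly those contained in $\alpha^\perp$;*
2. *some element of $H$ sends $\alpha$ to $-\alpha$.*

*Proof.* Among the nonnegative vectors $n\in v(\widetilde E)+\Lambda^\vee_{\mathbf Q}$, choose one which minimizes $\sum n_\ell$. Let $\Sigma=\{\ell\mid n_\ell=0\}$.

Since the sum of all the lines is $-9K_X$, Farkas' lemma gives condition (b) of Lemma 6.1. Over a finite extension of $F'$, the vector $n$ is the valuation of an integral point of $\mathcal Z_2$. Reducing this point gives condition (a).

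By Lemma 6.1, $\Sigma$ contains triangles. These are exactly the triangles minimizing $v(\widetilde E_\tau)$, so $\Sigma_0$ is $H$-stable. The linear form $n-v(\widetilde E)$ takes integral values on $\Sigma_0$.

If $\Sigma_0$ generates $\Lambda$, then $n$ is the unique representative of the coset which vanishes on $\Sigma_0$. It is therefore $H$-invariant, contrary to the hypothesis.

So $\Sigma_0=\mathcal L\cap\alpha^\perp$, which gives the first point. As $\alpha^\perp$ is a direct summand of $\Lambda$, the representatives vanishing on $\Sigma_0$ form a torsor under $\mathbf Z\alpha$. If the finite group $H$ fixed $\alpha$, it would act on this torsor by translations, hence trivially. This gives the second point. ∎

For $\ell\in\alpha^\perp$, number the pairs attached to $\ell$ so that the first three lie in $\alpha^\perp$. Set
$$
f_{\alpha,\ell}(p,q)=\sum_{i=1}^3\frac{p_{\ell_i'}q_{\ell_i''}+p_{\ell_i''}q_{\ell_i'}}{\prod_{j\le3,\ j\ne i}(t_i-t_j)} .
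$$

**Corollary 6.3.** *Let $v$ be admissible and let $(p,q)\in\mathcal B(F)$ have integral coordinates. Suppose that some $F$-point of $\mathcal C(p,q)$ is ramified. Then, for some root $\alpha$, all fifteen $f_{\alpha,\ell}$ vanish at the reduction of $(p,q)$.*

*Proof.* Take $\alpha$ as in Lemma 6.2, and let $\ell\in\alpha^\perp$. A scalar multiple of $\mu_\ell(\widetilde E)\in U^2_\ell$ is integral and reduces to $\big((t_i-t_4)(t_i-t_5)\big)_i$. Now reduce equation (4). ∎

For $p\in\mathcal T^\times$, let $Z(p)\subset\mathcal T$ be the union, over all roots $\alpha$, of the common zero loci of the fifteen functions $f_{\alpha,\ell}(p,\cdot)$.

**Lemma 6.4.** *The set $Z(p)$ contains no fibre of $\rho$. It meets every fibre over $X^\times$ in codimension at least 2.*

*Proof.* Choose a sixer such that the lines in $\alpha^\perp$ are the $c_{ij}$. As a function of $\theta\in T$, the expression $f_{\alpha,c_{ij}}(p,\theta q)$ is a linear combination of the six characters $\theta^{c_{mn}}$ with $m,n\notin\{i,j\}$. The coefficient of $\theta^{c_{mn}}$ vanishes only if $\rho q\in c_{mn}$. At most three lines pass through a point, so the combination is not zero.

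Suppose that the fifteen zero loci in a fibre over $X^\times$ share an irreducible hypersurface. The cocharacter $\ell\mapsto\ell\cdot a_i$ leaves $f_{\alpha,c_{ij}}$ invariant. So the hypersurface is stable under these six cocharacters, and also under the scalars. Together they generate $T$, which is absurd. ∎

### 6.3. Two unramified families

Choose a permutation $G$-lattice $\Pi$ with a map to $\Lambda^\vee$ which is surjective on the invariants of every subgroup of $G$ [CS77, Lemme 3]. The torus with cocharacter lattice $\Pi$ is the group of units $\mathbb A^\times$ of an étale $k$-algebra $\mathbb A$, which we regard as an affine space. We obtain a smooth surjection $\theta:\mathbb A^\times\to T$ whose kernel is a torus.

Fix $(p,q)\in\mathcal B_0(k)$. We consider two families of pairs, parametrized by a smooth variety $Y$:

- **(I)** $Y=\mathcal T$, with $r\mapsto(p,r)$;
- **(II)** $Y=\mathbb A$, with $s\mapsto(p,\theta(s)q)$.

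Let $Y_0$ be the dense open subset of $Y$ mapping to $\mathcal B_0$. The schemes $\mathcal C$ form an étale double cover $\widetilde Y_0\to Y_0$, with a tautological map $E:\widetilde Y_0\to\mathcal M$. Let $\widetilde Y\to Y$ be the normalization of $Y$ in this cover.

**Proposition 6.5.** *In both cases there is a closed subset $Z\subset Y\smallsetminus Y_0$, of codimension at least 2 in $Y$, such that the $T$-torsor $\partial E$ extends over the preimage of $Y\smallsetminus Z$ in $\widetilde Y$. Its corestriction extends over $Y\smallsetminus Z$.*

*Proof.* It suffices to show that $E$ is unramified at each codimension one point $\xi$ of $\widetilde Y$. Indeed, take a codimension one point of $Y$. Weak approximation for valuations then gives a rational map $f:\widetilde Y\dashrightarrow V^\times$ such that $E/\pi(f)$ is regular at all points above it. The norm of $E/\pi(f)$ is then regular too. This extends the two torsors locally. After shrinking, the finitely many neighbourhoods needed overlap only over $Y_0$, so the extensions glue.

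In case (I), the set $Z(p)$ has codimension at least 2 by Lemma 6.4, and Corollary 6.3 applies. The same argument handles the points $\xi$ lying over $\mathbb A^\times$ in case (II).

There remain the points $\xi$ lying over $\mathbb A\smallsetminus\mathbb A^\times$. Over $k'$, such a point dominates a coordinate hyperplane, say $s_1=0$. Suppose that $E$ is ramified at $\xi$, with root $\alpha$. The cocharacter $\lambda=v(\theta)$ is $H$-invariant, so $\lambda(\alpha)=0$ by Lemma 6.2.

Choose a sixer with $\alpha=b_i-a_i$. Up to a common additive constant, we then have
$$
\lambda(a_i)=\lambda(b_i)=\epsilon_i,\qquad\lambda(c_{ij})=-\epsilon_i-\epsilon_j,\qquad\sum\epsilon_i=0 .
$$
We may assume $\epsilon_1\le\dots\le\epsilon_6$. Then $\epsilon_3+\epsilon_5+\epsilon_6\ge0$. So $c_{56}$ minimizes $\lambda$ among the ten lines meeting $c_{34}$.

Scale $\widetilde E$ by an element of $T(F')$ so that $\min_\tau v(\widetilde E_\tau)=0$. Multiply equation (4) for $\ell=c_{34}$ by $\widetilde E_\ell\,\theta^{-c_{56}}$. It becomes
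$$
\sum_{\ell'}\kappa_{\ell'}\,\widetilde E_{\tau(\ell')}\,\theta^{\ell'-c_{56}}=0 .
$$
Here $\ell'$ runs over the ten lines meeting $\ell$, the triangle $\tau(\ell')$ contains $\ell$ and $\ell'$, and the $\kappa_{\ell'}$ are nonzero constants.

All terms are integral, and those with $\ell'\notin\alpha^\perp$ reduce to zero. The other $\widetilde E_\tau$ reduce to nonzero constants times a common factor, as in the proof of Corollary 6.3. We obtain a linear relation with constant coefficients among distinct Laurent monomials in $s_2,s_3,\dots$. The coefficient of the term $\ell'=c_{56}$ is nonzero. This is impossible. ∎

**Corollary 6.6.** *Fix $p\in\mathcal T^\times(k)$. The class $\mathrm{cores}\,\beta(p,r)\in H^1(k,T)$ is the same for all $r\in\mathcal T(k)$ with $(p,r)\in\mathcal B_0$.*

*Proof.* Over $\bar k$, the variety $\mathcal T\smallsetminus Z$ has trivial Picard group and only constant units, by (F3). So every $T$-torsor over it comes from $k$. ∎

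## 7. Finiteness over number fields

From now on, $k$ is a number field. Theorem 1.1 is trivial if $X(k)=\emptyset$, so we keep the previous setting.

### 7.1. An R-class containing an open set

Let $S_0$ be the set of places ramified in $k'$, and let $v_1$ be a finite place which splits completely in $k'$. Choose a quadratic extension $L_*/k$ which is split at $S_0$ and inert at $v_1$.

Since $\mathcal T$ is unirational, the quadruples $(e_1,e_2,\bar e_1,\bar e_2)$ with $e_1,e_2\in\mathcal T(L_*)$ are Zariski dense in $\mathcal T^4$. Apply Proposition 5.1 to one of them. The resulting pair $(p_*,q_*)$ is fixed by conjugation. Thus
$$
(p_*,q_*)\in\mathcal B_0(k),\qquad\mathcal C(p_*,q_*)=\mathrm{Spec}\,L_*,\qquad\beta(p_*,q_*)=0 .
$$

Fix a finite set $S$ of places containing $S_0$, $v_1$ and the archimedean places. We take it large enough for the following to hold at each $v\notin S$.

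- The valuation $v$ is admissible, and the coordinates of $p_*$ are units.
- The surface $X$ has good reduction, and $\mathcal T$ extends to a torsor over its model, on which the $w_\ell$ cut out the lines.
- The 27 characters $\ell$ are distinct on the group $T(\mathbf F_v)$ of points over the residue field.

The last condition excludes only finitely many places. Indeed, $T(\mathbf F_v)$ has at least $(|\mathbf F_v|-1)^7$ elements, of which $O(|\mathbf F_v|^6)$ lie in the kernel of a given nontrivial character.

Write $k_S=\prod_{v\in S}k_v$. Let $\Omega\subset\mathcal T(k_S)$ be the set of points $(q_v)$ such that, for each $v\in S$,
$$
(p_*,q_v)\in\mathcal B_0,\qquad\mathcal C(p_*,q_v)\simeq\mathrm{Spec}(L_*\otimes k_v),\qquad\beta(p_*,q_v)=0 .
$$
By the implicit function theorem, $\Omega$ is an open neighbourhood of $q_*$.

**Proposition 7.1.** *If $q\in\mathcal T(k)\cap\Omega$, then $\rho q\sim\rho q_*$.*

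*Proof.* We use family (II) for the pair $(p_*,q)$, and write $\beta(s)=\beta(p_*,\theta(s)q)$. It suffices to find $s\in Y_0(k)$ with $\beta(s)=0$. Corollary 4.4 then gives $\rho p_*\circ\rho q\sim\rho p_*\circ\rho q_*$. We conclude by applying (F1) to the birational involution $x\mapsto\rho p_*\circ x$.

To find $s$, we follow the pattern of the fibration method for families split in codimension one [Sk].

*Local solutions.* For $v\in S$, take $s_v=1$. Now let $v\notin S$. By Lang's theorem, the fibre of the integral torsor over $\rho q$ is trivial.

On its reduction, each $f_{\alpha,\ell}(p_*,\cdot)$ is a nonzero linear combination of characters, as in Lemma 6.4. These functions have bounded degree, so they vanish at only $O(|\mathbf F_v|^6)$ rational points. The implied constant does not depend on $q$ or $v$. We may therefore assume $S$ chosen so large that, for $v\notin S$, some rational point of the reduced fibre avoids all their zeros.

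Lift this point to an integral point $q_v$ over $\rho q$. The lifts are Zariski dense in the fibre, so we may require $(p_*,q_v)\in\mathcal B_0$. Apply Corollary 6.3 over each factor of the corresponding quadratic algebra. This gives $\beta(p_*,q_v)=0$.

The map $\theta:\mathbb A^\times(k_v)\to T(k_v)$ is surjective. It is so on integral points by Lang's theorem, and on valuations by the choice of $\Pi$. Hence $q_v=\theta(s_v)q$ for some $s_v\in Y_0(k_v)$.

*A global parameter.* Let $Z\subset\mathbb A$ be as in Proposition 6.5. For some finite set $S'\supset S$, the variety $\mathbb A\smallsetminus Z$, its finite cover and the torsor on this cover spread out over the ring of $S'$-integers. Choose a place $v_0\notin S'$ which splits completely in $k'$.

By (F4), there is an $s\in(\mathbb A\smallsetminus Z)(k)$ which is close to $s_v$ for $v\in S'$ and is integral outside $S'\cup\{v_0\}$. Then $s\in Y_0(k)$, and we may assume that $\theta(s)q\in\Omega$. Let $L$ be the corresponding quadratic algebra.

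The class $\beta(s)\in H^1(L,T)$ is trivial at every place of $L$:

- over $S'$, by continuity;
- over $v_0$, because $T$ is split there;
- elsewhere, because it extends to a torsor over the local ring of integers, and Lang's theorem applies.

So $\beta(s)\in\mathrm{Sha}(L,T)$. Moreover, by Corollary 6.6,
$$
\mathrm{cores}\,\beta(s)=\mathrm{cores}\,\beta(p_*,q_*)=0 .
$$

*Vanishing of the class.* The algebra $L$ is inert at $v_1$. So it is a field not contained in $k'$, and $\mathrm{Gal}(Lk'/L)=G$. It is also split at $S_0$.

The extensions $k'/k$ and $Lk'/L$ therefore have the same decomposition groups in $G$. These are the groups at the places over $S_0$ and, by Chebotarev's theorem, all the cyclic subgroups. By (F5), the corestriction $\mathrm{Sha}(L,T)\to\mathrm{Sha}(k,T)$ is an isomorphism. Hence $\beta(s)=0$. ∎

### 7.2. Proof of Theorem 1.1

Let $O\subset X^\times$ be the dense open set of points $x\ne\rho q_*$ such that the line $l$ joining $x$ to $\rho q_*$ meets $X$ in three distinct points of $X^\times$, and $\mathrm{pl}(l)$ is defined. The rational map
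$$
(r,r')\longmapsto r*(r'*q_*)
$$
is regular at every point $(r,r)$ with $\rho r\in O$. Its value there is $q_*$.

Suppose that $X(k)$ contains an infinite sequence $(x_n)$ of pairwise inequivalent points. We are free to pass to subsequences. By (F1), we may also replace $x_n$ by $x_n\circ z$ for a fixed $z\in X^\times(k)$. We make the following reductions.

- By compactness, $x_n$ converges to some $x_\infty\in X(k_S)$.
- For any point $x$ of $X$, the map $z\mapsto x\circ z$ is dominant. So, after composing with a general $z\in X(k)$, all the $x_n$ lie in $X^\times$.
- By (F3), we may assume that $\mathrm{cl}(x_n)$ does not depend on $n$.
- Compose with $z=x_1\circ\rho e$, for a general $e\in\mathcal T(k)$. By (1), we now have $\mathrm{cl}(x_n)=0$. We also have $x_\infty\in O(k_S)$.

Lift $x_n$ to $r_n\in\mathcal T(k)$. The class of the fibre is locally constant on $X(k_S)$, so $\rho$ has a continuous section $\varsigma$ near $x_\infty$. For large $n$, write $r_n=\theta_n\,\varsigma(x_n)$ with $\theta_n\in T(k_S)$.

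The closure of $T(k)$ in $T(k_S)$ contains $\theta(\mathbb A^\times(k_S))$, so it has finite index. We may therefore assume that all the $\theta_n$ lie in one coset of this closure. After multiplying the $r_n$ by suitable elements of $T(k)$, the sequence $(r_n)$ converges in $\mathcal T(k_S)$.

For large $m$ and $n$, the rational point $r_m*(r_n*q_*)$ then lies in $\Omega$. Put $y_n=x_n\circ\rho q_*$. Proposition 7.1 gives
$$
x_m\circ y_n\ \sim\ \rho q_*\ =\ x_n\circ y_n .
$$
Applying (F1) to the involution $x\mapsto x\circ y_n$, we get $x_m\sim x_n$. This contradicts the choice of the sequence. ∎

## 8. Perspectives and questions

**1. The exact number of classes.** Our proof does not compute $X(k)/R$. Corollary 4.4 gives a sufficient condition for R-equivalence, and we verified it only near one point.

**Question 8.1.** *Over a number field, is the map $\mathrm{cl}:X(k)/R\to H^1(k,T)$ injective?*

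**2. Other ground fields.** Sections 2 to 6 are valid over any field of characteristic zero. Section 7 uses local compactness and class field theory. In view of the examples of [STZ], the following question seems natural.

**Question 8.2.** *Is $X(k)/R$ finite for every smooth cubic surface over a field finitely generated over $\mathbf Q$?*

**3. Rationality of the torsor.** We have not decided whether $\mathcal T$ is stably or retract rational. Proposition 4.3 relates this problem to the symmetric square of $\mathcal M$. The class $\beta$ is what prevents us from deducing the triviality of R-equivalence on $\mathcal T$ directly from Proposition 3.1.
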